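\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathrm H^n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title[The hyperbolic lattice point theorem]{A nearly optimal error term in the hyperbolic lattice point theorem in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11P21, 11F72; Secondary 11B30, 22E40}
\keywords{Hyperbolic lattice point theorem, additive energy, double large sieve}

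\begin{document}
\begin{abstract}
Let $\Gamma$ be any lattice of isometries of $n$-dimensional real hyperbolic space. For every orbit and every centre, we prove that the number of orbit points in a ball of radius $R$ equals its usual main term up to $O(e^{(n-2+C_0/n^2)R})$, where $C_0$ is an absolute constant. The exponent of Lax and Phillips is $n-2+2/(n+1)$, and integral Lorentzian forms show that no exponent below $n-2$ is possible.
\end{abstract}

\maketitle

\section{Introduction}

The integral representations of a negative number by a quadratic form of signature $(n,1)$ make up finitely many orbits of a lattice acting on hyperbolic space $\Hy$. Ratcliffe and Tschantz \cite{RT} used this to count the representations by the Lorentzian form, and Lauret \cite{La} treated more general quadratic and hermitian forms. Both papers inherit their error terms from the hyperbolic lattice point theorem \cite{LP,Le,BMW}. Here we ask how small the error in that theorem really is.

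Let $\Gamma$ be a lattice in the isometry group of $\Hy$, cocompact or not. For $z,z'\in\Hy$ put
$$
N_R(z,z')=\#\{\gamma\in\Gamma:\dist(z,\gamma z')\le R\}.
$$
Let $\rho=(n-1)/2$. Let $\lambda_j=\rho^2-\nu_j^2$, with $\nu_j>0$, be the finitely many Laplace eigenvalues of $\Gamma\backslash\Hy$ below $\rho^2$, and let $\varphi_j$ be corresponding real orthonormal eigenfunctions. The problem is to find the least $\tau$ such that
\begin{equation}\label{eq:problem}
N_R(z,z')=\sum_j\frac{\pi^\rho\,\Gamma(\nu_j)}{\Gamma(\rho+\nu_j+1)}\,\varphi_j(z)\varphi_j(z')\,e^{(\rho+\nu_j)R}+O(e^{\tau R}).
\end{equation}
Lax and Phillips \cite{LP} proved \eqref{eq:problem} for every
\begin{equation}\label{eq:LP}
\tau>n-2+\frac2{n+1};
\end{equation}
see \cite{Le} for the endpoint. For $n=2$ this is Selberg's exponent $2/3$. Phillips and Rudnick \cite{PR} observed that arithmetic examples force $\tau\ge n-2$.

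We prove in Theorem~\ref{thm:main} that \eqref{eq:problem} holds, for every lattice and all $z,z'$, with
\begin{equation}\label{eq:new}
\tau=n-2+\frac{C_0}{n^2},
\end{equation}
where $C_0$ is absolute. Thus the gap between the upper and lower bounds drops from order $1/n$ to order $1/n^2$, with no arithmetic hypothesis. We do not reach $n-2$ itself. The constant $C_0$ is effective but we have not computed it, and \eqref{eq:new} improves \eqref{eq:LP} only when $n$ is large.

The improvements of \eqref{eq:LP} that we know in the literature concern special points, generic points or averages. Chatzakos, Cherubini, Lester and Risager \cite{CCLR} save a power of a logarithm for the modular group at Heegner points of different discriminants. Chatzakos and Dimakis \cite{CD} obtain square root cancellation at almost every centre, and Katsivelos \cite{Ka} studies averages for $n\ge3$. The Euclidean counterpart of our question, for ellipsoids in large dimension, was settled by Bentkus and G\"otze \cite{BG}.

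The proof uses spectral theory only for a smoothed count. Cutting geodesics at their midpoints turns the remainder into bilinear exponential sums. If the remainder is large, the Balog--Szemer\'edi--Gowers theorem shows that many orbit points, viewed in $\R^{n+1}$ and multiplied by suitable scalars, form a set with few differences. These scalars are the main difficulty. For general separated sets they create resonances, which stop such arguments at $n-2+1/n$ (Example~\ref{ex:barrier}). For an orbit we show that the scalar is nearly multiplicative along words in $\Gamma$. We then use the invariance of the Lorentzian form to construct short vectors in which the scalars cancel.

The main outside tools are the double large sieve of Bombieri and Iwaniec \cite{BI} and the cone decoupling theorem of Bourgain and Demeter \cite{BD}. The principle that large values of an exponential sum are either very close or far apart comes from \cite{BG}. Comparing a bilinear sum with a factorization norm is a device familiar from communication complexity \cite{LS}.

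Section~2 contains the geometric preliminaries, and Section~3 treats sets with few differences. Section~4 finds the scalars and Section~5 removes them. The main theorem is proved in Section~6, which ends with a remark and two examples.

\section{Hyperbolic space}

Put $d=n-1$, $D=n+1$ and $e(t)=e^{2\pi it}$. On $\R^D$ we use the Euclidean norm $|x|$ and the form
$$\ip xy=x_Dy_D-x_1y_1-\dots-x_ny_n.$$
We take $\Hy=\{x:\ip xx=1,\ x_D>0\}$, so that $\cosh\dist(x,y)=\ip xy$. Let $o=(0,\dots,0,1)$ and let $G$ be the isometry group. The singular values of $m\in G$ are $\|m\|,1,\dots,1,\|m\|^{-1}$, where $\log\|m\|=\dist(o,mo)$.

We use the parameters
$$
X=\cosh R=2Y^2,\qquad E=X^{1/d},\qquad h=E^{A_1/d},\qquad M=E^{A_2}.
$$
The letter $C$ denotes constants \emph{independent of $n$}, which may change at each occurrence. The constants in $O$, $\ll$ and $\asymp$ may depend on $n,\Gamma,z,z'$ and on fixed test functions. The order of choices is as follows. The constants $C$ of Proposition~\ref{prop:rescale} determine the absolute constant $A_1$. The other constants $C$ may depend on $A_1$, but never on $A_2$. We then take $A_2$ to be a large absolute constant, then $n$ large, and finally $X$ large. In particular
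\begin{equation}\label{eq:order}
h\le E,\qquad \log X\le E,\qquad E^C\le M^{1/100},\qquad M^C\le X^{1/100}.
\end{equation}

A family of points of $\Hy$ is \emph{separated} if each hyperbolic unit ball contains $O(1)$ of them. The sets $g\Gamma z$ and $g\Gamma z'$ are separated uniformly in $g\in G$. Let $P$ be a separated family whose points have norm $\asymp r$. Comparing volumes gives
\begin{equation}\label{eq:caps}
\#\{v\in P:\ v/|v|\text{ lies in a given ball of radius }s\}\ll(sr)^d\qquad(s\ge1/r).
\end{equation}
Hence, for any scalars $c(v)\asymp1$, a unit cube contains $O(1)$ of the vectors $c(v)v$.

For $p\in\Hy$ choose $g_p\in G$ with $g_pp=o$. Let $A$ and $B$ consist of the points of $g_p\Gamma z$ and $g_p\Gamma z'$, respectively, with last coordinate in $[Y/4,4Y]$. Let $\mu$ and $\nu$ be $Y^{-d}$ times counting measure on $A$ and $B$; both have mass $O(1)$. Throughout, $\psi$ is a function whose Fourier transform is supported in $\frac12\le|t|\le2$ and lies in a fixed bounded subset of $C_c^\infty$. The letters $\alpha,\beta$ always denote functions of modulus at most one. For $K\ge1$ put
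$$
\Delta_p(K)=\sup_{\alpha,\beta}\Big|\iint\alpha(v)\beta(w)\,\psi\Big(\frac{\ip vw-X}K\Big)\,d\mu(v)\,d\nu(w)\Big|.
$$

\begin{lemma}\label{lem:midpoint}
Let $s_\gamma=\ip z{\gamma z'}$ and $\chi\in C_c^\infty(\frac12,2)$. Then
$$
\sum_{\gamma\in\Gamma}\chi\Big(\frac{s_\gamma}X\Big)\psi\Big(\frac{s_\gamma-X}K\Big)\ll X^d\int_{\Gamma\backslash\Hy}\Delta_p(K)\,dp.
$$
\end{lemma}

\begin{proof}
Take a smooth $f\ge0$ supported in $[\frac14,4]$ and equal to $1$ on $[\frac12,2]$. The integral $\int_{\Hy}f(\ip vp/Y)f(\ip wp/Y)\,dp$ depends only on $s=\ip vw/X$. Placing $v,w$ symmetrically about $o$, we find that it equals
$$
I(s)=\int_{\Hy}\prod_\pm f\big(p_D\sqrt{s+1/X}\pm p_1\sqrt{s-1/X}\big)\,dp.
$$
On $[\frac12,2]$ we have $I\gg1$, and each derivative of $I$ is $O(1)$. Write $\chi=(\chi/I)I$ and unfold. Up to the orders of two stabilizers, the sum becomes the integral over $p\in\Gamma\backslash\Hy$ of
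$$
\sum_{v\in A,\,w\in B}f\Big(\frac{v_D}Y\Big)f\Big(\frac{w_D}Y\Big)\,\frac\chi I\Big(\frac{\ip vw}X\Big)\,\psi\Big(\frac{\ip vw-X}K\Big).
$$
A Fourier series in the bounded variables $(v/Y,w/Y)$ separates $v$ from $w$ in the factor $\chi/I$, at a cost $O(1)$.
\end{proof}

Call $v\in A$ \emph{factorizable} if the points of the segment $[o,v]$ at distance $i\log M$ from $o$, for $i=0,1,2,3$, all lie within $\log h$ of $g_p\Gamma z$. We make the same definition for $B$, using $z'$.

\begin{lemma}\label{lem:cusp}
Outside a set of $p\in\Gamma\backslash\Hy$ of volume $O(h^{-d/2})$, the non-factorizable points of $A$ and of $B$ have measure at most $h^{-d/2}$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of points farther than $\log h$ from $\Gamma z$. The geometry of the cusps gives $\vol(\Gamma\backslash\mathcal C)\ll h^{-d}$. Since $\Gamma z$ is separated, $\mathcal C$ meets the ball of radius $r$ about $z$ in volume $O(e^{dr}h^{-d})$. By unfolding and polar coordinates about $z$, the number of non-factorizable $v\in A$ has integral
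$$\ll\sum_{i=0}^3M^{id}(Y/M^i)^dh^{-d}\ll Y^dh^{-d}$$
over $\Gamma\backslash\Hy$. Apply Markov's inequality.
\end{proof}

Fix $g\in G$ with $go=z$. For each factorizable $v$, choose orbit points $g_p\gamma_iz$ near the four points in the definition. Put
$$
m_1=g_p\gamma_1g,\qquad m_i=g^{-1}\gamma_{i-1}^{-1}\gamma_ig\quad(i=2,3),\qquad u=(m_1m_2m_3)^{-1}v.
$$
We identify $v$ with this one \emph{word} $(m_1,m_2,m_3,u)$. Let $S_1,\dots,S_4$ be the sets of letters that occur in the four positions. The triangle inequality gives the following facts for $i=1,2,3$.
\begin{itemize}
\item[(F1)] We have $M/h^2\le\|m_i\|\le Mh^2$ and $\|m_1\cdots m_i\|\le M^ih$.
\item[(F2)] The point $m_{i+1}\cdots m_3u$ lies in $g^{-1}\Gamma z$, and its norm is within a factor $O(h)$ of $Y/M^i$.
\item[(F3)] The family $(mo)_{m\in S_i}$ is separated, and a hyperbolic unit ball contains $m^{-1}o$ for $O(h^d)$ elements $m\in S_i$.
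\end{itemize}
In particular $|S_i|\le E^CM^d$ for $i\le3$, and $|S_4|\le E^C(Y/M^3)^d$.

\begin{lemma}\label{lem:energy}
Let $P$ be separated, with points of norm $\asymp r$, and let $\xi(u)=c(u)u$ with $c(u)\asymp1$. For $1/r\le\delta\le1$, the number of quadruples in $P$ satisfying
$$|\xi(u_1)+\xi(u_2)-\xi(u_3)-\xi(u_4)|\le\delta$$
is $O_\varepsilon(\delta r^{3d-1+\varepsilon})$.
\end{lemma}

\begin{proof}
We use decoupling in the following form (\cite{BD}; see also \cite[Thm.~1.2]{GO}). Let $\widehat f$ be supported in the $O(s)$-neighbourhood of a truncated light cone in $\R^{d+2}$, with $d\ge2$. Write $f=\sum f_\vartheta$ according to sectors of aperture $s^{1/2}$. Then
$$\|f\|_4^4\ll_\varepsilon s^{1-d-\varepsilon}\sum_\vartheta\|f_\vartheta\|_4^4.$$

Take $s=\delta/r\ge r^{-2}$, so that the points $\xi(u)/r$ lie within $O(s)$ of the cone. Let $\widehat f$ be a sum of identical nonnegative bumps of radius $O(s)$ centred at these points. By Plancherel's theorem, our count is $\ll s^{1-d-\varepsilon}$ times the number of such quadruples, with $O(\delta)$ in place of $\delta$, that lie in a single sector. There are $O(s^{-d/2})$ sectors, each with $O((s^{1/2}r)^d)$ points by \eqref{eq:caps}. Three points determine the fourth up to $O(1)$ choices. The total is $\ll s^{1-\varepsilon}r^{3d}$.
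\end{proof}

\section{Crystals}

In this section all sets are finite subsets of $\R^D$, and all measures are positive, finitely supported and of mass $O(1)$. Let $N(W,s)$ be the number of cubes of the grid $s\Z^D$ that meet $W$. For measures $\sigma,\sigma'$ put
$$P(\sigma,s)=(\sigma\times\sigma)\{(x,x'):|x-x'|\le s\}$$
and
$$
\disc_t(\sigma,\sigma')=\sup_{\alpha,\beta}\Big|\iint\alpha(x)\beta(y)\,e(t\ip xy)\,d\sigma(x)\,d\sigma'(y)\Big|.
$$
The quantity $P(\sigma,s)$ is comparable to the sum of $\sigma(q)^2$ over the grid cubes $q$. Hence $P(\sigma,Ls)\ll L^DP(\sigma,s)$ for $L\ge1$. Suppose that the supports have diameters $O(r)$ and $O(r')$, and that $|t|rr'\ge1$. The double large sieve \cite[Lemma~2.4]{BI} states that
\begin{equation}\label{eq:sieve}
\disc_t(\sigma,\sigma')^2\ll(|t|rr')^D\,P\Big(\sigma,\frac1{|t|r'}\Big)P\Big(\sigma',\frac1{|t|r}\Big).
\end{equation}

We also use two results on finite subsets of abelian groups \cite{Ru,TV}, applied after rounding to a grid.
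\begin{itemize}
\item (Pl\"unnecke--Ruzsa) If $|W_0+W_i|\le L|W_0|$ for $1\le i\le k$, then $|W_1+\dots+W_k|\le L^k|W_0|$.
\item (Balog--Szemer\'edi--Gowers) If $x_1+x_2=x_3+x_4$ has at least $|W|^3/L$ solutions in $W$, where $L\ge2$, then some $W'\subset W$ has $|W'|\ge L^{-C}|W|$ and $|W'-W'|\le L^C|W|$.
\end{itemize}

Let $1\le r\ll Y$ and $0<\delta\le1$. A set $W$ of diameter $O(r)$ is \emph{$r$-full} if
$$N(W,1)\ge X^{-C}r^D.$$
It is an \emph{$(r,\delta)$-crystal} if, in addition,
$$N(W-W,\delta)\le X^Cr^D.$$
In that case $N(kW-kW,\delta)\le X^Cr^D$ for each absolute constant $k$, where $kW$ is the $k$-fold sumset. A measure is \emph{$r$-spread} if its support has diameter $O(r)$ and every unit cube has mass at most $X^Cr^{-D}$. Every full set carries a spread probability measure. Since $r^2\ll X$, we may replace $r^D$ by $r^d$ in these definitions. For instance, $\mu$ and $\nu$ are $Y$-spread.

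For a function $\kappa$ on $W\times W'$, let $\|\kappa\|$ be the infimum of $\sum|c_l|$ over all representations $\kappa(x,y)=\sum c_l\alpha_l(x)\beta_l(y)$. We call $t$ \emph{resonant} for $(W,W')$ if
$$\|e(t\ip xy)\|\le X^C.$$
Each use of the words full, crystal, spread and resonant carries its own constant $C$, determined by the earlier ones.

The norm is submultiplicative. It decreases under restriction and is subadditive over unions. Thus the difference of two resonant numbers is resonant, and resonance for $(W,W')$ implies resonance for $(W-W,W')$. Translating a set changes neither resonance nor $\disc_t$. Suppose that the sets have diameter $O(r)$ and that $|t|r\delta\ll1$. Then moving their points by $O(\delta)$ changes $\|e(t\ip xy)\|$ and $\disc_t$ by bounded factors, because $\|e(\kappa)\|\le\exp(2\pi\|\kappa\|)$. Finally, for probability measures on $W$ and $W'$, integrating the identity $e(t\ip xy)e(-t\ip xy)=1$ gives
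\begin{equation}\label{eq:dual}
\disc_t(\sigma,\sigma')\ge\|e(t\ip xy)\|^{-1}.
\end{equation}

\begin{lemma}\label{lem:gap}
If $\sigma,\sigma'$ are $r$-spread and $\disc_t(\sigma,\sigma')\ge X^{-C}$, then
$$|t|\le E^Cr^{-2}\qquad\text{or}\qquad|t|\ge E^{-C}.$$
The same holds if $t$ is resonant for two $r$-full sets. The resonant $t$ in a bounded interval then have Lebesgue measure at most $E^Cr^{-2}$.
\end{lemma}

\begin{proof}
We have $P(\sigma,s)\le X^C(\max(s,1)/r)^D$. For $r^{-2}\le|t|\le1$, \eqref{eq:sieve} therefore gives
$$\disc_t(\sigma,\sigma')^2\le X^C\max\big(|t|,\,1/(|t|r^2)\big)^D.$$
Take $D$-th roots. The second assertion follows from \eqref{eq:dual}. The third follows by applying the second to differences of resonant numbers.
\end{proof}

\begin{lemma}\label{lem:resonant}
Let $W,W'$ be $(r,\delta)$-crystals and let $|t|r\delta\ll1$. If they carry $r$-spread measures with $\disc_t(\sigma,\sigma')\ge X^{-C}$, then $t$ is resonant for $(W,W')$.
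\end{lemma}

\begin{proof}
Round the sets to $\delta\Z^D$. There are $\alpha,\beta$, supported on $W,W'$, such that
$I=\sum\alpha(x)\beta(y)e(t\ip xy)$ has modulus at least $X^{-C}r^{2D}$. For $x\in W$ and $y\in W'$, shifting the variables of summation gives
$$
I\,e(-t\ip xy)=\sum_{x',y'}e(t\ip{x'}{y'})\,\big[\alpha(x+x')e(t\ip x{y'})\big]\,\big[\beta(y+y')e(t\ip{x'}y)\big].
$$
Here $x'\in W-W$ and $y'\in W'-W'$, so there are at most $X^Cr^{2D}$ terms.
\end{proof}

\begin{lemma}\label{lem:crystal}
Let $E^{-C}\le|t|\ll1$.
\begin{itemize}
\item[(i)] If $t$ is resonant for two $Y$-full sets, then both are $(Y,1/Y)$-crystals.
\item[(ii)] If $U\subset A$ and $\disc_t(\mu|_U,\nu)\ge X^{-2}$, then $U$ contains a $(Y,1/Y)$-crystal. The same holds for subsets of $B$.
\end{itemize}
\end{lemma}

\begin{proof}
In \eqref{eq:sieve} we may replace the scale $1/(|t|Y)$ by $1/Y$, at a cost $E^{CD}\le X^C$.

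(i) Call the sets $W,W'$. Let $\sigma$ be uniform on a subset of $W-W$ with one point in each occupied cube of side $1/Y$. Let $\sigma'$ be a spread probability measure on $W'$. Since $t$ is resonant for $(W-W,W')$, \eqref{eq:dual} and \eqref{eq:sieve} give
$$X^{-C}\le Y^{2D}\,N(W-W,1/Y)^{-1}\,Y^{-D}.$$

(ii) Put $\sigma=\mu|_U*\mu|_U$. By Cauchy--Schwarz, $\disc_t(\sigma,\nu)\gg X^{-4}$. Then \eqref{eq:sieve} gives $P(\sigma,1/Y)\ge X^{-C}Y^{-D}$. After rounding to $Y^{-1}\Z^D$, the set $U$ therefore has at least $X^{-C}Y^{3d}$ additive quadruples. As $|U|\ll Y^d$, the Balog--Szemer\'edi--Gowers theorem applies.
\end{proof}

\begin{lemma}\label{lem:slice}
Let $W$ be an $(r,\delta)$-crystal and $k$ an absolute constant. For any rectangular box $\mathcal B$ with all sides at least $1$,
$$N((kW-kW)\cap\mathcal B,\delta)\le X^C\vol(\mathcal B).$$
\end{lemma}

\begin{proof}
Choose a maximal $W^*\subset W$ such that the translates of the doubled box by $W^*$ are disjoint. Then $O(|W^*|)$ translates of $\mathcal B$ cover $W$, so $|W^*|\ge X^{-C}r^D/\vol(\mathcal B)$. On the other hand,
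$$|W^*|\,N((kW-kW)\cap\mathcal B,\delta)\ll N((k+1)W-kW,\delta)\le X^Cr^D.$$
The lemma follows.
\end{proof}

In the next lemma $\lambda W$ denotes a dilate.

\begin{lemma}\label{lem:ratio}
Let $W,W'$ be $(r,\delta)$-crystals with $r\ge X^{1/3}$ and $\delta\le X^{-1/3}$. Consider the numbers $\lambda\asymp1$ for which an $r$-full subset of $\lambda W$ lies within $O(\delta)$ of $W'$. They can be covered by $E^C$ intervals of length $\delta/r$.
\end{lemma}

\begin{proof}
Apply Pl\"unnecke--Ruzsa with the full subset as $W_0$. This gives $N(W'\pm\lambda W,\delta)\le X^Cr^D$. Let $\lambda,\lambda'$ be two such numbers, with $s=\lambda-\lambda'\ge\delta/r$. A second application, with $W_0=W'$, gives $N(W'+sW,\delta)\le X^Cr^D$. Since $sW$ has diameter $O(sr)$,
$$
N(W'+sW,\delta)\gg N(W',sr)\,N(W,\delta/s)\ge X^{-C}\min(r,1/s)^D\min(r,sr/\delta)^D.
$$
Thus $\min(r,1/s)\min(r,sr/\delta)\le E^Cr$. Both $r$ and $1/\delta$ exceed $E^C$, so $s\le E^C\delta/r$ or $s\ge E^{-C}$.
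\end{proof}

\section{Rescaling}

Fourier inversion writes $\Delta_p(K)$ as an average of exponential sums. If $\Delta_p(K)\ge1/X$, each of these sums may still be as small as $1/X$. We now rescale the points so that one of them becomes as large as $E^{-C}$.

\begin{proposition}\label{prop:rescale}
Let $1\le K\le X^{99/100}$. Then $\Delta_p(K)\le E^C/X$ for all $p$. If $\Delta_p(K)\ge1/X$, then $K\le E^C$, and there are subsets $U\subset A$ and $V\subset B$, positive functions $a,b\asymp1$ on them, and a number $t$ with $|t|\asymp1/K$, with the following properties. The sets $\{a(v)v:v\in U\}$ and $\{b(w)w:w\in V\}$ are $(Y,1/Y)$-crystals, and for some $\alpha,\beta$
\begin{equation}\label{eq:large}
\Big|\int_U\int_V\alpha(v)\beta(w)\,e\big(t\,a(v)b(w)(\ip vw-X)\big)\,d\nu\,d\mu\Big|\ge E^{-C}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume $\Delta_p(K)\ge1/X$. Fix weights attaining the supremum, and put
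$$
\Delta(U,V)=K\int\widehat\psi(Kt)\int_U\int_V\alpha(v)\beta(w)\,e\big(t(\ip vw-X)\big)\,d\nu\,d\mu\,dt,
$$
so that $|\Delta(A,B)|=\Delta_p(K)$. For some $|t|\asymp1/K$ we have $\disc_t(\mu,\nu)\gg1/X$. Lemma~\ref{lem:gap} then gives $K\le E^C$.

By Lemma~\ref{lem:crystal}(ii), we can remove disjoint crystals $U_1,U_2,\dots$ from $A$ until the rest has $\disc_t<X^{-2}$ against $\nu$ whenever $\frac12\le K|t|\le2$. In the same way we remove crystals $V_1,V_2,\dots$ from $B$. The remaining points contribute $O(X^{-2})$ to $\Delta(A,B)$. Each crystal has measure at least $X^{-C}$, so there are at most $X^C$ of them.

Let $\Sigma_{jk}$ be the symmetric set of $t$ with $\frac12\le K|t|\le2$ and
$$\disc_t(\mu|_{U_j},\nu|_{V_k})\ge X^{-2}\mu(U_j)\nu(V_k).$$
Call $U_j$ and $V_k$ \emph{adjacent} if $\Sigma_{jk}$ is nonempty. By Lemmas~\ref{lem:resonant} and~\ref{lem:gap}, the elements of $\Sigma_{jk}$ are resonant for $(U_j,V_k)$, and $\Sigma_{jk}$ has measure at most $E^C/X$. Hence
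\begin{equation}\label{eq:pieces}
\frac{|\Delta(U_j,V_k)|}{\mu(U_j)\nu(V_k)}\ll
\begin{cases}E^C/X&\text{if $U_j$ and $V_k$ are adjacent,}\\ X^{-2}&\text{otherwise.}\end{cases}
\end{equation}
Summing over $j,k$ proves that $\Delta_p(K)\le E^C/X$.

Let $\eta=E^{-C}$ be small in terms of the constant in \eqref{eq:pieces}. As long as the unused $V_k$ adjacent to some $U_j$ have total measure at least $\eta$, group them into a cluster. This produces $O(1/\eta)$ clusters. By \eqref{eq:pieces}, the unused $V_k$ contribute at most $1/(2X)$. So there is a cluster $V$, all of whose pieces are adjacent to one $U_{j_0}$, such that
\begin{equation}\label{eq:cluster}
|\Delta(U,V)|\ge E^{-C}/X.
\end{equation}
Here $U$ is the union of the $U_j$ adjacent to some piece of $V$.

For $V_k\subset V$ choose $b_k>0$ with $b_k/K\in\Sigma_{j_0k}$, and put $W'=\bigcup b_kV_k$. By subadditivity, $1/K$ is resonant for $(U_{j_0},W')$. Thus $W'$ is a crystal by Lemma~\ref{lem:crystal}(i). For $U_j\subset U$ choose an adjacent $V_k\subset V$ and $a_j>0$ with $a_jb_k/K\in\Sigma_{jk}$. By Lemma~\ref{lem:resonant}, $1/K$ is resonant for $(a_jU_j,W')$. It is therefore resonant for $(W,W')$, where $W=\bigcup a_jU_j$. So $W$ is a crystal too.

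Set $a=a_j$ on $U_j$ and $b=b_k$ on $V_k$. Replacing $t$ by $tab$ for each pair $(v,w)$ gives
$$
\Delta(U,V)=K\int\!\int_U\!\int_Vab\,\widehat\psi(Ktab)\,\alpha\beta\,e\big(tab(\ip vw-X)\big)\,d\nu\,d\mu\,dt.
$$
If $ta_jb_k\in\Sigma_{jk}$ for some $j,k$, then $t$ is resonant for $(W,W')$ by Lemma~\ref{lem:resonant}. Such $t$ have measure at most $E^C/X$, and the other $t$ contribute $O(X^{-2})$. By \eqref{eq:cluster}, the inner double integral has modulus at least $E^{-C}$ for some $t$. Mellin inversion in $ab$ removes the factor $ab\,\widehat\psi(Ktab)$ at a cost $O(1)$.
\end{proof}

\section{Short vectors}

The factor $e(-tXa(v)b(w))$ in \eqref{eq:large} cannot be absorbed into the weights. We record it in an extra coordinate. On $\R^D\times\R$ put
$$[(x,\theta),(y,\theta')]=\ip xy-X\theta\theta',\qquad\tilde v=(a(v)v,\,a(v)).$$
Define $\Disc_t$ like $\disc_t$, with this form in place of $\ip\cdot\cdot$. The goal of this section is to make the extra coordinate negligible.

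\begin{proposition}\label{prop:short}
Let $U\subset A$ consist of factorizable points. Let $a\asymp1$ be such that $\{a(v)v:v\in U\}$ lies in a $(Y,1/Y)$-crystal $W$. Let $\tilde\mu$ be the image of $\mu|_U$ under $v\mapsto\tilde v$. Suppose that $\Disc_t(\tilde\mu,\sigma)\ge E^{-C}$ for some measure $\sigma$ of mass $O(1)$. Then there are numbers $s,L$ with
$$E^{-C}\le s\le M^{C/d},\qquad M^{1/2}\le L\le M^2,$$
and a probability measure $\mu'$ on $\R^D\times\R$, such that:
\begin{itemize}
\item[(i)] $\Disc_t(\mu',\sigma)\ge E^{-C}$;
\item[(ii)] $|x|\ll Ls$ and $|\theta|\le X^{-1/2}$ on the support of $\mu'$;
\item[(iii)] $x$ lies in any given ball of radius $s$ with probability at most $E^CL^{-d}$.
\end{itemize}
\end{proposition}

We keep these hypotheses for the rest of the section. Put
$$F_\beta(\tilde x)=\int\beta(\tilde y)\,e(t[\tilde x,\tilde y])\,d\sigma(\tilde y).$$
At \emph{level} $i$ we split a word into its \emph{prefix} $\pi$, consisting of the first $i$ letters, and its \emph{tail} $\omega$. For $i\le3$ we write $v(\omega)=m_{i+1}\cdots m_3u$.

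Give each of the first three positions the size $M^d$, and the last position the size $(Y/M^3)^d$. A set of words, or of parts of words, is \emph{dense} if its cardinality is at least $E^{-C}$ times the product of the sizes of its positions. Each $|S_i|$ is at most $E^C$ times the size of its position. Hence a dense set of pairs has a dense set of dense fibres, and these fibres contain most of the pairs.

For a suitable $\beta$, the words of $U$ with $|F_\beta(\tilde v)|\ge E^{-C}$ form a dense set. By dyadic pigeonholing, it has a dense subset $\Omega_0$ on which $\|m_i\|\asymp M_i$ and the tails of level $i$ satisfy $|v(\omega)|\asymp Y_i$. Here $M_i$ and $Y_i$ are fixed, and $Y_0=Y$. We set
$$\delta=M^8/Y,\qquad\epsilon=X^{-1/3}.$$

\subsection{The scalars are nearly multiplicative}

\begin{lemma}\label{lem:product}
There are functions $c_i\asymp1$ and a dense set $\Omega\subset\Omega_0$ on which
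\begin{equation}\label{eq:product}
a(m_1,m_2,m_3,u)=c_1(m_1)c_2(m_2)c_3(m_3)c_4(u)+O(M^8/X).
\end{equation}
For a tail $\omega$, let $c(\omega)$ be the product of the factors belonging to its letters. For $0\le i\le3$, the set
$$W_i=\{c(\omega)v(\omega):\ \omega\text{ is a tail of level $i$ of a word in }\Omega\}$$
is a $(Y_i,\delta)$-crystal.
\end{lemma}

\begin{proof}
Let $\pi$ be a prefix of level $i\in\{1,2,3\}$ that has a dense set of tails in $\Omega_0$. Put
$$W_\pi=\{a(\pi,\omega)v(\omega):(\pi,\omega)\in\Omega_0\}.$$
This set is $Y_i$-full by (F2) and \eqref{eq:caps}. The matrix $g_\pi=m_1\cdots m_i$ has only one singular value above $1$. So it maps $W_\pi-W_\pi$ into the intersection of $W-W$ with a box of volume $O(YY_i^{D-1})$. By Lemma~\ref{lem:slice} and $\|g_\pi^{-1}\|\le M^4$, the set $W_\pi$ is a $(Y_i,M^4/Y)$-crystal.

Suppose that two prefixes $\pi,\pi^0$ have a dense set of common tails. Sort these tails by the ratio $a(\pi,\omega)/a(\pi^0,\omega)$ into $O(X)$ intervals of length $M^4/(YY_i)\ll M^8/X$. The intervals holding a proportion less than $X^{-2}$ can be discarded. Lemma~\ref{lem:ratio}, applied to $W_{\pi^0}$ and $W_\pi$, shows that at most $E^C$ intervals remain. So the ratio is constant, up to $O(M^8/X)$, on a dense set of common tails.

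For $i=1,2,3$ we now find a letter $m_i^0$, a function $c_i$ and a dense set $\Omega_i\subset\Omega_{i-1}$ with the following property. Every $(m_1,\dots,m_i,\omega)\in\Omega_i$ satisfies $(m_1^0,\dots,m_i^0,\omega)\in\Omega_0$ and
\begin{equation}\label{eq:induct}
a(m_1,\dots,m_i,\omega)=c_1(m_1)\cdots c_i(m_i)\,a(m_1^0,\dots,m_i^0,\omega)+O(M^8/X).
\end{equation}
Let $\Omega'$ be the dense set of pairs $(m_i,\omega)$ that have a dense set of prefixes in $\Omega_{i-1}$. By Cauchy--Schwarz there is an $m_i^0$ such that the pairs $(m_i,\omega)\in\Omega'$ with $(m_i^0,\omega)\in\Omega'$ form a dense set. For each $m_i$ with a dense fibre in this set, apply the previous paragraph to the prefixes $(m_1^0,\dots,m_{i-1}^0,m_i)$ and $(m_1^0,\dots,m_i^0)$. Let $c_i(m_i)$ be the constant found there. The surviving pairs, with their prefixes in $\Omega_{i-1}$, form $\Omega_i$.

Take $\Omega=\Omega_3$ and $c_4(u)=a(m_1^0,m_2^0,m_3^0,u)$. Each $W_i$ is full. By \eqref{eq:product} and \eqref{eq:induct}, it lies within $O(\delta)$ of the crystal $W_{(m_1^0,\dots,m_i^0)}$, or of $W$ when $i=0$.
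\end{proof}

By deleting the words that contain rare letters, we choose a dense $\Omega^*\subset\Omega$ with this property: each letter occurring in position $i\le3$ of a word of $\Omega^*$ has a dense set of completions to a word of $\Omega$.

\subsection{Passing to a lower level}

A \emph{state of level $i$} consists of tails $\omega_1,\dots,\omega_k$ of level $i$, a sign for each, and a dense set $\Pi$ of prefixes. We require that $(\pi,\omega_l)\in\Omega^*$ for all $\pi\in\Pi$ and all $l$. We also require that, for some $\beta$,
\begin{equation}\label{eq:state}
|F_\beta(\tilde x(\pi))|\ge E^{-C}\quad(\pi\in\Pi),\qquad\text{where }\ \tilde x(\pi)=\sum_l\pm\tilde v(\pi,\omega_l).
\end{equation}
The set $\Omega^*$, with one empty tail, is a state of level $4$. For $i\le3$, the \emph{vector} and the \emph{scalar} of a state are
$$x=\sum_l\pm c(\omega_l)v(\omega_l),\qquad\theta=\sum_l\pm c(\omega_l).$$

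\begin{lemma}\label{lem:select}
Consider a state of level $i\ge2$. Let $S$ be the set of last letters of the prefixes in $\Pi$, partitioned into classes. Let $\xi:S\to\R^D$ satisfy $|\xi|\ll r$. For six letters put
$$\Xi=\xi(m^1)+\xi(m^2)+\xi(m^3)-\xi(m^4)-\xi(m^5)-\xi(m^6).$$
Suppose that, for independent uniform letters from any one class, $|\Xi|\le\delta$ has probability at most $\mathfrak p\le1/M$. Then there are six letters in one class such that
$$\delta<|\Xi|\ll r(M\mathfrak p)^{1/D},$$
and such that the tails $(m^j,\omega_l)$, with the product signs, belong to a state of level $i-1$.
\end{lemma}

\begin{proof}
Put $s=r(M\mathfrak p)^{1/D}\le r$. Choose a class with probability proportional to its size, and choose $m^1,m^2,m^3$ independently in it. Let $q$ be the grid cube of side $s$ containing $\xi(m^1)+\xi(m^2)+\xi(m^3)$. Let $(m^4,m^5,m^6)$ be a conditionally independent copy of this triple, given the class and $q$.

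Within a class, the cubes of probability less than $M^{-1/2}(s/r)^D=M^{1/2}\mathfrak p$ have total probability $O(M^{-1/2})$. The other cubes contribute at most $\mathfrak p/(M^{1/2}\mathfrak p)$ to the probability that $|\Xi|\le\delta$. So this event has probability $O(M^{-1/2})$, while $|\Xi|\ll s$ always holds.

For a prefix $\pi'$ of level $i-1$ and a point $\tilde y$, put
$$f(m)=\alpha(\pi',m)\,e(t[\tilde x(\pi',m),\tilde y]).$$
Here $\alpha$ vanishes outside $\Pi$ and cancels the argument of $F_\beta(\tilde x)$ on $\Pi$. Average over $\pi'$ uniformly in $S_1\times\dots\times S_{i-1}$, and over $\tilde y$ with respect to $\sigma$. By \eqref{eq:state}, the average of $|\mathbb E_{m\in S}f(m)|$ is at least $E^{-C}$. Conditioning first on the class and then also on $q$, Jensen's inequality gives
$$
|\mathbb E_{m\in S}f(m)|^6\le\mathbb E\,f(m^1)f(m^2)f(m^3)\overline{f(m^4)f(m^5)f(m^6)}.
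$$
We average this inequality. It follows that, with probability at least $E^{-C}$, the six letters have the following property. For a dense set of $\pi'$, all six prefixes $(\pi',m^j)$ lie in $\Pi$ and
$$\Big|F_1\Big(\sum_j\pm\tilde x(\pi',m^j)\Big)\Big|\ge E^{-C}.$$
By \eqref{eq:order}, some such choice has $|\Xi|>\delta$.
\end{proof}

Apply the lemma at level $4$, with a single class, $\xi(u)=c_4(u)u$ and $r=Y_3$. Convolving a measure with a probability measure increases $P(\cdot,\delta)$ by at most a bounded factor. So Lemma~\ref{lem:energy} bounds the required probability by
$$E^C\delta r^{-d-1}\le M^9r^{-D}.$$
We obtain a state of level $3$ with
\begin{equation}\label{eq:size}
\delta<|x|\le M^{C/d}
\end{equation}
and $\theta\ll1$. We shall apply Lemma~\ref{lem:select} twice more. Every state considered from now on therefore has equally many plus and minus signs, and at most $108$ of each.

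\subsection{The orbit of a short vector}

Consider a state of level $i\in\{1,2,3\}$ satisfying \eqref{eq:size}. Note that $|x|\le E$ by \eqref{eq:order}. Let $S$ be the set of last letters of $\Pi$. For $m\in S$ put
$$c(m)=c_i(m),\qquad\xi(m)=c(m)\,mx.$$
Then $\xi(m)$ lies in the sumset $W^+=108W_{i-1}-108W_{i-1}$.

\begin{lemma}\label{lem:orbit}
After replacing $\Pi$ by a dense subset, there is an $L\in[M^{1/2},M^2]$ such that $|\xi(m)|\asymp L|x|$ on $S$. A ball of radius $|x|$ contains $\xi(m)$ for a proportion at most $E^CL^{-d}$ of $S$. Moreover, $|x|\ge E^{-C}$.
\end{lemma}

\begin{proof}
Suppose that $|mx|\le M^{1/2}|x|$. Then $|\ip x{m^{-1}o}|\le M^{1/2}|x|$. So the direction of $m^{-1}o$, as a point of the sphere $S^d$ at infinity, lies in a fixed slab of width $O(M^{-2/5})$. The part of the sphere in this slab is covered by $O(M^{(d-1)/5})$ caps of radius $M^{-1/5}$. By (F3) and \eqref{eq:caps}, there are at most $E^CM^{d-1/5}$ such letters. We discard them, and fix $|mx|/|x|\asymp L$ by dyadic pigeonholing.

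The singular value decomposition shows that the direction of $mx$ is within $O(1/L)$ of that of $\pm mo$. If $\xi(m)$ lies in a given ball of radius $|x|$, the direction of $mo$ is therefore confined to two balls of radius $O(1/L)$. By (F3) and \eqref{eq:caps}, this happens for $O((M_i/L)^d)$ letters. This proves the second assertion.

Since $|x|>\delta$, it follows that $N(\xi(S),\delta)\ge E^{-C}L^d$. Lemma~\ref{lem:slice} gives
$$E^{-C}L^d\le X^C\max(1,L|x|)^D.$$
Thus $L\le E^C\max(1,L|x|)$. As $L\ge M^{1/2}$, we conclude that $|x|\ge E^{-C}$.
\end{proof}

Divide $S$ into classes by sorting the values $c(m)$ into intervals of length $\epsilon$. After one more dyadic pigeonholing, there are $J\ll1/\epsilon$ classes, all of comparable size. Restricting to a class loses a factor $J$ in Lemma~\ref{lem:orbit}. The next lemma, which is the central step, recovers this factor.

\begin{lemma}\label{lem:key}
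Let $m^1,m^2,m^3$ be independent and uniform in one class. For every $\zeta\in\R^D$,
$$\mathbb P\big(|\xi(m^1)+\xi(m^2)+\xi(m^3)-\zeta|\le\delta\big)\le ML^{-d}.$$
\end{lemma}

\begin{proof}
Put $r=L|x|$. We may assume $|\zeta|\ll r$. Let $\Lambda$ be the part of $W^+$ in a ball of radius $O(r)$ about $0$ that contains $\xi(S)$. By Lemmas~\ref{lem:orbit} and~\ref{lem:slice}, $\Lambda$ is an $(r,\delta)$-crystal. The distribution $\sigma_0$ of $\xi(m)$ on our class is $r$-spread. Let $\mathcal T$ be the set of $\tau$ with $|\tau|\le1/\epsilon$ and $\disc_\tau(\sigma_0,\sigma_0)\ge1/X$. Since $r\delta\le\epsilon$, Lemma~\ref{lem:resonant} shows that each $\tau\in\mathcal T$ is resonant for $(\Lambda,\Lambda)$.

We first bound the probability in terms of the Lebesgue measure $|\mathcal T|$. Put $\epsilon'=E^2\epsilon$. On the class,
$$\ip{\xi(m)}{\xi(m)}=c(m)^2\ip xx$$
is constant up to $O(\epsilon')$. Put $y=\zeta-\xi(m^2)-\xi(m^3)$. Our event forces $\ip yy$ into a fixed interval of length $O(\epsilon')$. Majorizing this interval by a Fej\'er kernel bounds the probability of that by
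$$
\ll\epsilon'\int_{|\tau|\le1/\epsilon'}\big|\mathbb E\,e(\tau\ip yy)\big|\,d\tau\ll X^{-1}+\epsilon'|\mathcal T|,
$$
because the integrand is at most $\disc_{2\tau}(\sigma_0,\sigma_0)$. Given $m^2$ and $m^3$, the probability that $|\xi(m^1)-y|\le\delta$ is at most $E^CJL^{-d}$. It therefore suffices to prove
\begin{equation}\label{eq:tradeoff}
J\,|\mathcal T|\ll M^{1/20}/\epsilon.
\end{equation}

Next we transfer the resonances from level $i-1$ to level $i$. Let $r_0=M^{1/4}$, and let $\Lambda'$ be the part of $W_i-W_i$ in the ball of radius $\sqrt D\,r_0$ about $0$. Fix any $m\in S$ and put $Z=c(m)m$. By the choice of $\Omega^*$, the points $y\in W_i$ with $Zy\in W_{i-1}$ form a $Y_i$-full set. The image under $Z$ of a cube of side $r_0$ meets only $O(M_i)$ grid cubes of that side. By pigeonholing twice, we find an $r_0$-full set $P_m$ of such points for which $P_m$ and $ZP_m$ each lie in a cube of side $r_0$. For $y_0\in P_m$ we then have
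$$P_m-y_0\subset\Lambda',\qquad Z(P_m-y_0)\subset\Lambda.$$
In particular $\Lambda'$ is full, and so it is an $(r_0,\delta)$-crystal by Lemma~\ref{lem:slice}.

Let $\tau\in\mathcal T$. Since $\ip{Zy}{Zy'}=c(m)^2\ip y{y'}$, the number $\tau c(m)^2$ is resonant for $(P_m-y_0,P_m-y_0)$. By \eqref{eq:dual} and Lemma~\ref{lem:resonant}, it is resonant for $(\Lambda',\Lambda')$, a pair that does not depend on $m$. Put $Q=\{c(m)^2:m\in S\}$. Taking differences, every element of the product set $(Q-Q)(\mathcal T-\mathcal T)$ is resonant for this pair. By Lemma~\ref{lem:gap} and \eqref{eq:order},
\begin{equation}\label{eq:miss}
(Q-Q)(\mathcal T-\mathcal T)\cap[\kappa/b,\kappa b]=\emptyset,\qquad\text{where }\kappa=M^{-1/4},\ b=M^{1/20}.
\end{equation}

Finally we count scale by scale. Let $\ell$ be the least integer with $b^{-\ell}\le\epsilon$; it is bounded in terms of $n$. Let $0\le j<\ell$. By \eqref{eq:miss}, either $Q$ has no difference in $[b^{-j-1},b^{-j}]$, or $\mathcal T$ has no difference in $[\kappa b^j,\kappa b^{j+1}]$. So one of the ratios
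$$
\frac{N(Q,b^{-j-1})}{N(Q,b^{-j})},\qquad\frac{N(\mathcal T,\kappa b^j)}{N(\mathcal T,\kappa b^{j+1})}
$$
is $O(1)$, and the other is $O(b)$. Multiplying over $j$ gives
$$N(Q,b^{-\ell})\,N(\mathcal T,\kappa)\ll b^\ell\,N(Q,1)\,N(\mathcal T,\kappa b^\ell)\ll\frac b{\epsilon\kappa}.$$
Since $J\ll N(Q,b^{-\ell})$ and $|\mathcal T|\le\kappa N(\mathcal T,\kappa)$, this proves \eqref{eq:tradeoff}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:short}]
Start from the state of level $3$. By Lemmas~\ref{lem:orbit} and~\ref{lem:key}, Lemma~\ref{lem:select} applies with $r=L|x|$ and $\mathfrak p=ML^{-d}$. The vector of the new state is $\Xi$, and
$$\delta<|\Xi|\ll|x|\,(M^2L^2)^{1/D}\le|x|\,M^{6/D}.$$
So \eqref{eq:size} persists. The new scalar is $\theta\sum_j\pm c(m^j)\ll\epsilon|\theta|$, because the six letters lie in one class.

Repeating this once, we reach a state of level $1$ that satisfies \eqref{eq:size} and $\theta\ll\epsilon^2$. Apply Lemma~\ref{lem:orbit} to it. Put $s=|x|$, and let $\mu'$ be the distribution of $\tilde x(m)$ for $m$ uniform in $\Pi$. By \eqref{eq:product},
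$$\tilde x(m)=\big(\xi(m)+O(\delta),\ c_1(m)\theta+O(M^8/X)\big).$$
This gives (ii) and (iii), and (i) follows from \eqref{eq:state}.
\end{proof}

\section{Main theorem}

We first combine the two preceding sections.

\begin{proposition}\label{prop:shell}
There are absolute constants $C_0$ and $n_0$ such that, for $n\ge n_0$ and $X^{C_0/n^2}\le K\le X^{99/100}$,
$$\sum_{\gamma\in\Gamma}\chi\Big(\frac{s_\gamma}X\Big)\psi\Big(\frac{s_\gamma-X}K\Big)\ll X^{n-2}.$$
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:midpoint}, we must show that $\int\Delta_p(K)\,dp\ll1/X$. Choose $A_1$ so that $h^{d/2}=E^{A_1/2}$ is much larger than the powers $E^C$ in Proposition~\ref{prop:rescale}. The exceptional set of Lemma~\ref{lem:cusp} then contributes $O(1/X)$.

Suppose that $p$ is not exceptional and that $\Delta_p(K)\ge1/X$. Proposition~\ref{prop:rescale} gives $K\le E^C$ and \eqref{eq:large}. The latter remains true after we remove the non-factorizable points from $U$ and $V$. Apply Proposition~\ref{prop:short} to $A$, obtaining $\mu',s,L$. Then apply it to $B$ with $\sigma=\mu'$, obtaining $\nu',s',L'$. We have
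$$\Disc_t(\mu',\nu')\ge E^{-C},\qquad|t|\asymp1/K.$$

On the supports of these measures, $\|e(-tX\theta\theta')\|\ll1$. So their projections to $\R^D$ satisfy $\disc_t\ge E^{-C}$. Apply \eqref{eq:sieve} with $r=Ls$ and $r'=L's'$. By \eqref{eq:order}, we have $1/(|t|r')\le s$ and $1/(|t|r)\le s'$. Therefore
$$
E^{-C}\le\Big(\frac{LL'ss'}K\Big)^DE^C(LL')^{-d}=E^C(LL')^2\Big(\frac{ss'}K\Big)^D\le\frac{M^C}{K^D}.
$$
Hence $K\le M^{C/d}=X^{CA_2/d^2}$, which is false if $C_0$ is large enough. So $\Delta_p(K)<1/X$ for every non-exceptional $p$.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ with the following property. Let $n\ge2$, let $\Gamma$ be any lattice in the isometry group of $\Hy$, and let $z,z'\in\Hy$. Then, as $R\to+\infty$,
$$
N_R(z,z')=\sum_j\frac{\pi^\rho\,\Gamma(\nu_j)}{\Gamma(\rho+\nu_j+1)}\,\varphi_j(z)\varphi_j(z')\,e^{(\rho+\nu_j)R}+O\big(e^{(n-2+C_0/n^2)R}\big).
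$$
The implied constant depends on $\Gamma$, $z$ and $z'$.
\end{theorem}

\begin{proof}
After enlarging $C_0$, the theorem follows from \eqref{eq:LP} when $n$ is bounded. So let $n$ be large. Put $K_0=X^{C_0/n^2}$, and choose $K_1=2^lK_0$ in $(\frac12X^{99/100},X^{99/100}]$. Take an even Schwartz function $\phi$ such that $\widehat\phi$ is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. Let $H$ be the indicator function of $(-\infty,0]$, and let $H_K$ be its convolution with $K^{-1}\phi(\cdot/K)$. Take $\chi\ge0$ equal to $1$ near $1$. The function
$$k(s)=H(s-X)-\chi(s/X)\,(H-H_{K_1})(s-X)$$
is smooth, and
\begin{equation}\label{eq:split}
\begin{split}
N_R(z,z')=\sum_\gamma k(s_\gamma)&+\sum_\gamma\chi(s_\gamma/X)\,(H_{K_0}-H_{K_1})(s_\gamma-X)\\
&+\sum_\gamma\chi(s_\gamma/X)\,(H-H_{K_0})(s_\gamma-X).
\end{split}
\end{equation}

\emph{The second sum.} We have $H_{K/2}-H_K=\psi(\cdot/K)$ for a fixed admissible $\psi$. By Proposition~\ref{prop:shell}, this sum is $O(X^{n-2}\log X)$.

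\emph{The third sum.} The function $|H-H_1|$ decreases rapidly. So it has a Schwartz majorant $\Phi$ with $\widehat\Phi$ supported in $[-1,1]$; one can take a series of translates of a single nonnegative function of this kind. A dyadic partition of the frequencies gives
$$
\Phi(s/K_0)=\sum_K\frac{K_0}K\,\psi_K(s/K)+\frac{K_0}{K_1}\,\Phi_1(s/K_1).
$$
Here $K$ runs over $K_0,2K_0,\dots,K_1$, the $\psi_K$ are admissible, and $\Phi_1$ lies in a bounded set of Schwartz functions. By \eqref{eq:LP}, an interval of length $K_1$ in $[X/2,2X]$ contains $s_\gamma$ for $O(K_1X^{n-2})$ elements $\gamma$. This and Proposition~\ref{prop:shell} show that the third sum is $O(K_0X^{n-2})$.

\emph{The first sum.} Let $\mathcal L$ be the positive Laplacian, and let $\omega_\lambda$ be the spherical function of eigenvalue $\lambda$. Put
$$\tilde k(\lambda)=\int_{\Hy}k(\ip op)\,\omega_\lambda(p)\,dp.$$
The first sum is the kernel of $\tilde k(\mathcal L)$ on $L^2(\Gamma\backslash\Hy)$ at $(z,z')$. On functions of $s=\ip op$ we have $-\mathcal L=(s^2-1)\partial_s^2+ns\,\partial_s$. Hence $(1+\mathcal L)^nk\ll(X/K_1)^{2n}\ll X^{n/50}$. For $\lambda\ge\rho^2$ we have $|\omega_\lambda|\ll(1+r)e^{-\rho r}$ at distance $r$ from $o$. It follows that
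$$(1+\lambda)^n\,|\tilde k(\lambda)|\ll X^{\rho+n/50}\log X\ll X^{n-2}\qquad(\lambda\ge\rho^2).$$
By elliptic regularity, evaluation at a point is bounded on the domain of $(1+\mathcal L)^{n/2}$. So the spectrum in $[\rho^2,\infty)$ contributes $O(X^{n-2})$.

The rest of the spectrum contributes $\sum_j\tilde k(\lambda_j)\varphi_j(z)\varphi_j(z')$. The number $\tilde k(\lambda_j)$ differs from the integral of $\omega_{\lambda_j}$ over the ball of radius $R$ by
$$\int(H-H_{K_1})(s-X)\,\Psi(s/X)\,ds,$$
where $\Psi\in C_c^\infty(\frac12,2)$ has all derivatives $O(X^{n-2})$. This is $O(1)$, because the Fourier transform of $H-H_{K_1}$ vanishes for $|t|\le1/(2K_1)$. Finally, the standard expansion of the spherical function shows that the integral over the ball is
$$\frac{\pi^\rho\,\Gamma(\nu_j)}{\Gamma(\rho+\nu_j+1)}\,e^{(\rho+\nu_j)R}+O(e^{(n-2)R}).$$
Inserting these estimates in \eqref{eq:split} completes the proof.
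\end{proof}

\begin{remark}
The term $C_0/n^2$ comes from taking a $D$-th root twice. In Section~4 a loss $X^C$ becomes a loss $X^{C/n}$ in the correlation \eqref{eq:large}. In Proposition~\ref{prop:shell} that loss is compared with the gain $K^{-D}$. To reach the exponent $n-2+\varepsilon$ in this way, one would need to repeat the rescaling with ever smaller losses. We have not been able to do so.
\end{remark}

\begin{example}
We recall the lower bound of \cite{PR}. Let $\Gamma$ be the group of integral matrices in $G$, which underlies the count for the Lorentzian form in \cite{RT,La}. Take $z=z'=o$. Then every $s_\gamma$ is an integer, and there are $\asymp X^{n-1}$ elements with $X\le s_\gamma\le2X$. So $N_R(o,o)$ has jumps of size $\gg e^{(n-2)R}$. The exponent in Theorem~\ref{thm:main} is therefore within $C_0/n^2$ of the best possible one.
\end{example}

\begin{example}\label{ex:barrier}
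Section~4 uses only that $A$ and $B$ are separated. The following construction shows why more is needed. Take a generic rotation of $\Z^n$, and write its points as $(x,y)\in\R^d\times\R$. For large $q$, keep the points such that $|x|\le q$, $q\le y\le1.1q$, and $y^2$ is within $\frac1{10}$ of an integer. By Weyl's equidistribution theorem there are $\asymp q^n$ of them.

Put $X=q^{2n/d+\varepsilon}$, and send $(x,y)$ to the point $(x,yX^{-1/2})$ of the upper half-space. By the Borel--Cantelli lemma, the coordinates $x$ are $\gg q^{-1/d-\varepsilon/2}$ apart. We thus obtain a separated set of $X^{d/2-O(\varepsilon)}$ points in a ball of radius $\frac12\log X+O(1)$. If $s$ is the hyperbolic cosine of the distance between two of them, then
$$2yy'\,(s/X-1)=|(x,y)-(x',y')|^2-y^2-y'^2+o(1).$$
The right side is within $\frac14$ of an integer. Hence $s/X-1$ never lies in $[0.15q^{-2},0.3q^{-2}]$, and the values $s$ miss an interval of length $\gg X^{1/n}$ near $X$. For a lattice orbit, Theorem~\ref{thm:main} shows that every such gap has length $O(X^{C_0/n^2})$.
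\end{example}

\end{document}
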